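\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\G}{\mathsf G}
\newcommand{\K}{\mathsf K}
\newcommand{\A}{\mathsf A}
\newcommand{\M}{\mathsf M}
\newcommand{\Ps}{\mathsf P}
\newcommand{\U}{\mathsf U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\Mx}{\mathcal M}
\newcommand{\Oc}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The dichotomy for Weyl chamber flows]{The Hopf-Tsuji-Sullivan dichotomy for Weyl chamber flows of arbitrary discrete subgroups}
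\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the original Hopf-Tsuji-Sullivan theorem to every discrete subgroup of every semisimple Lie group. The Weyl chamber flow is conservative for Haar measure if and only if the Poincar\'e series diverges at $2\rho$. For a Zariski dense group, it is ergodic if and only if this series diverges for every discrete projection of the group. We prove the same dichotomy, with products of Patterson-Sullivan measures, for arbitrary subgroups of products of transverse groups. As an application, we find finitely generated groups whose Weyl chamber flow is ergodic although all of its one-parameter subflows are dissipative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a discrete group of isometries of $\mathbb H^n$. By work of Hopf, Tsuji and Sullivan (see \cite{Su,AS}), the geodesic flow of $\Gamma\backslash\mathbb H^n$ is conservative and ergodic for the Liouville measure when $\sum_{\gamma}e^{-(n-1)d(o,\gamma o)}$ diverges, and dissipative otherwise. No hypothesis on $\Gamma$ is needed.

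Canary, Zhang and Zimmer \cite{CZZ} proved a higher rank dichotomy for the Patterson-Sullivan measures of transverse groups. Transversality ensures that two shadows which meet are essentially nested, and their Borel-Cantelli argument rests on this. For a general discrete group, shadows can cross like rectangles of different shapes.

In this paper we give an argument which allows shadows to cross. It yields the higher rank version of the classical theorem for all discrete subgroups. It also extends the dynamical part of the dichotomy in \cite{CZZ} to all subgroups of products of transverse groups.

\bigskip

Let $\G$ be a connected semisimple real Lie group without compact factors. A finite center plays no role below, so we assume that the center is trivial and write $\G=\G_1\times\dots\times\G_k$ with each $\G_i$ simple. Let $\kappa:\G\to\fa^+$ be the Cartan projection, let $2\rho$ be the sum of the positive restricted roots with multiplicity, and let $\F=\G/\Ps$ be the Furstenberg boundary with its Lebesgue measure $\lambda$. The \emph{Weyl chamber flow} of a discrete group $\Gamma\subset\G$ is the right action of $\A=\{a_v=\exp v:v\in\fa\}$ on $\Gamma\backslash\G/\M$, equipped with Haar measure $m$. Put
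$$
Q_\Gamma(T)=\sum_{\gamma\in\Gamma,\ \norm{\kappa(\gamma)}\le T}e^{-2\rho(\kappa(\gamma))}.
$$
We say that $\Gamma$ is of \emph{divergence type} if $Q_\Gamma(\infty)=+\infty$, and of \emph{convergence type} otherwise. The \emph{conical limit set} $\Lambda^{\rm con}(\Gamma)$ consists of the flags $g\Ps$ such that $\Gamma ga_{v_n}$ is bounded in $\Gamma\backslash\G$ for some unbounded sequence $v_n\in\fa^+$.

\begin{theorem}[see Theorem \ref{thm:haar}]\label{intro:haar}
For any discrete subgroup $\Gamma\subset\G$ we have the following dichotomy.
\begin{itemize}
\item If $\Gamma$ is of divergence type, then $\lambda(\Lambda^{\rm con}(\Gamma))=1$, and both the Weyl chamber flow and the action of $\Gamma$ on $(\F^{(2)},\lambda\otimes\lambda)$ are conservative.
\item If $\Gamma$ is of convergence type, then $\lambda(\Lambda^{\rm con}(\Gamma))=0$, and both actions are dissipative and non-ergodic.
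\end{itemize}
\end{theorem}

Here $\F^{(2)}$ is the space of transverse pairs of flags. In higher rank divergence does not imply ergodicity, as the product of a lattice and a Schottky group shows. We prove that a convergent projection is the only obstruction. For a non-empty $I\subset\{1,\dots,k\}$, let $p_I$ denote the projection to the factors indexed by $I$.

\begin{theorem}[see Section \ref{sec:ergodic}]\label{intro:ergodic}
Suppose $\Gamma\subset\G$ is discrete and Zariski dense. The following are equivalent:
\begin{enumerate}
\item The Weyl chamber flow is ergodic.
\item The action of $\Gamma$ on $(\F^{(2)},\lambda\otimes\lambda)$ is ergodic.
\item For every non-empty $I$, the group $p_I(\Gamma)$ is either non-discrete or of divergence type.
\end{enumerate}
\end{theorem}

The method is quantitative, and it applies to every subspace of $\fa$. Let $\W$ be the Weyl group.

\begin{theorem}[see Section \ref{sec:haar}]\label{intro:quant}
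Suppose $\Gamma\subset\G$ is discrete.
\begin{enumerate}
\item For every sufficiently large compact $B\subset\Gamma\backslash\G$ and all $T\ge1$,
$$
m\Big(\bigcup_{\norm v\le T}Ba_v\Big)\asymp\frac{T^{\dim\fa}}{Q_\Gamma(T)}.
$$
\item A non-zero subspace $V\subset\fa$ acts conservatively on $\Gamma\backslash\G$ if
$$
\sum_{\gamma\in\Gamma,\ \dist(\W\kappa(\gamma),V)\le R}e^{-2\rho(\kappa(\gamma))}=+\infty
$$
for some $R>0$, and dissipatively otherwise.
\end{enumerate}
\end{theorem}

We turn to Patterson-Sullivan measures, using the terminology of \cite{CZZ}. For $1\le i\le k$, let $\Gamma_i$ be a non-elementary $\Ps_{\theta_i}$-transverse subgroup of some semisimple Lie group, with limit set $\Lambda_i$. Let $\phi_i\in\fa_{\theta_i}^*$ have finite critical exponent. Let $\mu_i$ and $\bar\mu_i$ be $\phi_i$- and $\bar\phi_i$-Patterson-Sullivan measures for $\Gamma_i$, both of dimension $\beta_i$, and put
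$$
w_i(g)=e^{-\beta_i\phi_i(\kappa(g))}+e^{-\beta_i\phi_i(\kappa(g^{-1}))}.
$$

\begin{theorem}[see Section \ref{sec:products}]\label{intro:products}
Let $\Gamma$ be any subgroup of $\Gamma_1\times\dots\times\Gamma_k$, acting on $\prod_i(\Lambda_i^{(2)},\bar\mu_i\otimes\mu_i)$. For non-empty $I\subset\{1,\dots,k\}$, put
$$
Q_I=\sum_{\gamma\in p_I(\Gamma)}\ \prod_{i\in I}w_i(\gamma_i).
$$
The action is conservative if $Q_{\{1,\dots,k\}}=+\infty$, and dissipative otherwise. It is ergodic if and only if $Q_I=+\infty$ for every $I$.
\end{theorem}

When $k=1$ and $\Gamma=\Gamma_1$, this is the statement about pairs of flags in \cite[Thm.\ 1.4]{CZZ}.

The geodesic flow of a $\Z^d$-cover of a closed hyperbolic manifold is ergodic exactly when $d\le2$, see Rees \cite{Re}. We obtain the corresponding thresholds in higher rank.

\begin{corollary}[see Section \ref{sec:examples}]\label{intro:examples}
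Let $\Delta$ be a torsion-free cocompact lattice in $\mathsf{Isom}^+(\mathbb H^n)$, $n\ge2$, and let $\pi:\Delta\to H$ be a surjective homomorphism.
\begin{enumerate}
\item The Weyl chamber flow of $\{(\gamma_1,\gamma_2)\in\Delta^2:\pi(\gamma_1)=\pi(\gamma_2)\}$ is ergodic if $H$ has polynomial growth of degree at most $4$, and dissipative otherwise.
\item If the degree is exactly $4$, then every one-parameter subflow of this ergodic flow is dissipative.
\item If $H=\Z^d$, then the Weyl chamber flow of $\{\gamma\in\Delta^k:\sum_i\pi(\gamma_i)=0\}$ is ergodic when $d\le2k$, and dissipative otherwise.
\end{enumerate}
\end{corollary}

In (2) one may take $\Delta$ to be a surface group and $H$ to be $\Z^4$ or the Heisenberg group. The resulting groups are finitely generated, Zariski dense and of infinite covolume. They contain a product of two non-abelian free groups, so they are not transverse for any $\theta$.

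Two limitations should be stated. First, if $\G$ is simple of rank at least two, then only lattices are of divergence type \cite{Qu}. So the new cases of Theorems \ref{intro:haar} and \ref{intro:ergodic} occur when $\G$ has several factors. Second, we do not prove a dichotomy for an arbitrary conformal measure of an arbitrary discrete group. Our proofs use the product structure of the measures above.

\subsection{The framework for the proofs}
We show that the translates of a compact set $B$ under the flow satisfy an $L^2$ maximal inequality. We then apply it to the function recording the time that an orbit spends in $B$. Wherever the orbit visits $B$ even once, the maximal function is at least the truncated Poincar\'e series. If the series diverges, the translates of $B$ therefore fill too little volume for $B$ to contain a wandering set. The argument uses only intersections of two translates of $B$, whereas the Borel-Cantelli argument needs three.

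\subsection*{Historical remarks}
\begin{enumerate}
\item The dichotomy of \cite{CZZ} was extended by Kim-Oh-Wang \cite{KOW1}, Blayac-Canary-Zhu-Zimmer \cite{BCZZ} and Kim-Zimmer \cite{KZ1,KZ2}. Their ergodicity results concern transverse groups or convergence groups.
\item Burger-Landesberg-Lee-Oh \cite{BLLO} proved a dichotomy for one-parameter subflows of Zariski dense groups. Kim-Oh-Wang \cite{KOW2} treated subspace flows in the transverse setting. Corollary \ref{intro:examples}(2) shows that recurrence of the whole flow need not be visible in any one-parameter subflow.
\item The model for Section \ref{sec:criterion} is the theorem of Fitzsimmons-Salisbury \cite{FS} comparing hitting probabilities of multiparameter Markov processes with capacities. The idea of proving such bounds by a maximal inequality also comes from that theory, where Cairoli's inequality is used; see \cite{Kh}. The number $4$ in Corollary \ref{intro:examples} is the familiar critical dimension for intersections of two random walks.
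\item Iteration of one-dimensional maximal operators goes back to Jessen-Marcinkiewicz-Zygmund \cite{JMZ}. Such estimates were used on semisimple groups by Knapp-Williamson \cite{KW}. Our proofs of ergodicity are density point versions of Hopf's argument.
\end{enumerate}

\section{Background and notation}

We write $f\lesssim g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if $f\lesssim g\lesssim f$. Constants may depend on the groups, the measures, and any fixed radius or compact set.

\subsection{Semisimple Lie groups}
Our reference is \cite{Kn}. Let $\K$ be the maximal compact subgroup defining $\kappa$, let $\M$ be the centralizer of $\A$ in $\K$, and let $\Sigma$ be the set of restricted roots. The measure $\lambda$ is the $\K$-invariant probability measure on $\F$, and $\F^{(2)}=\G/\M\A$. The Killing form norm on $\fa$ satisfies
$$
\norm{\kappa(ghg')-\kappa(h)}\le\norm{\kappa(g)}+\norm{\kappa(g')}.
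$$
So the compact sets $C_R=\{g:\norm{\kappa(g)}\le R\}$, which are symmetric and bi-$\K$-invariant, satisfy $C_RC_S\subset C_{R+S}$. We normalize Haar measure so that every bi-$\K$-invariant $f\ge0$ satisfies
\begin{equation}\label{eq:cartan}
\int_\G f=\int_{\fa^+}f(a_v)J(v)\,dv,\qquad J(v)=\prod_{\alpha\in\Sigma^+}(\sinh\alpha(v))^{\dim\fg_\alpha}.
\end{equation}
The Poisson transform is an isometry on $L^\infty(\F)$, see \cite{Fu}. In particular,
\begin{equation}\label{eq:poisson}
\lambda(Z)>0\quad\Longrightarrow\quad\sup_{g\in\G}\lambda(g^{-1}Z)=1.
\end{equation}

\subsection{Conservative and dissipative actions}
Consider a continuous action of a locally compact group on a locally compact, second countable space which preserves a Radon measure. A Borel set $S$ is \emph{wandering} if $S\cap gS$ is null for all $g$ outside a compact set. The action is \emph{conservative} if every wandering set is null. We call it \emph{dissipative} if almost every orbit map is proper. The points with proper orbit map form a countable union of wandering sets, so this implies the usual measurable notion.

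Throughout, $V$ is a non-zero Euclidean space, and we write its actions as $x\mapsto xa_v$.

\begin{observation}\label{obs:convergent}
Suppose $V$ acts on $(X,m)$ and $\int_Vm(B\cap Ba_v)\,dv<\infty$ for every compact $B$. Then the action is dissipative.
\end{observation}

\begin{proof}
Given $B$, let $B'=\bigcup_{\norm v\le1}Ba_v$. Almost every $x\in B'$ spends finite time in $B'$, so its set of return times to $B$ is bounded. Now exhaust $X$ by compact sets.
\end{proof}

Our flows arise as follows. A discrete group $\Gamma$ acts properly on $\U=Y\times V$, commutes with translations, and preserves a measure $\tilde m=\eta\otimes dv$. The measure $\eta$ has full support, and $Y$ has no isolated points. The measure on $X=\Gamma\backslash\U$ is given by $\int_Xf\,dm=\int_\U\chi f\,d\tilde m$, where $\chi\ge0$ is any Borel function with $\sum_\gamma\chi\circ\gamma=1$. For the Weyl chamber flow, $\U=\G/\M\cong\F^{(2)}\times\fa$.

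\begin{observation}\label{obs:transfer}
In this situation:
\begin{enumerate}
\item $V$ is ergodic on $X$ if and only if $\Gamma$ is ergodic on $Y$.
\item If $V$ is conservative on $X$, then $\Gamma$ is conservative on $Y$.
\item If $V$ is dissipative on $X$, then $\Gamma$ is dissipative and non-ergodic on $Y$.
\end{enumerate}
\end{observation}

\begin{proof}
The invariant sets of the two actions correspond, which gives (1). If $S\subset Y$ is wandering and relatively compact, then the image of $S\times\{\norm v\le1\}$ in $X$ is wandering, which gives (2).

Suppose $\gamma_ny$ is bounded for distinct $\gamma_n$. Then $\gamma_n(y,0)a_{v_n}$ is bounded for suitable $v_n$, and $v_n\to\infty$ by properness. So in (3) almost every orbit map of $\Gamma$ is proper. Such an orbit is closed and discrete, hence not dense. In an ergodic action with full support, almost every orbit is dense.
\end{proof}

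\section{A recurrence criterion}\label{sec:criterion}

In this section we show that a maximal inequality gives a converse to Observation \ref{obs:convergent}.

\begin{definition}\label{def:max}
An action of $V$ on $(X,m)$ has the \emph{maximal property} if for each compact $B\subset X$ there is an operator $\Mx$ on non-negative Borel functions such that:
\begin{enumerate}
\item $\norm{\Mx f}_2\lesssim\norm f_2$,
\item $\Mx$ commutes with the action of $V$,
\item $\Mx f(x)\ge\int_Bf\,dm$ for every $x\in B$.
\end{enumerate}
\end{definition}

This property passes to subspaces of $V$.

\begin{proposition}\label{prop:criterion}
Suppose the action has the maximal property, and let $d=\dim V$. For a compact set $B$ of positive measure, put
$$
E(T)=\int_{\norm v\le T}m(B\cap Ba_v)\,dv,\qquad B(T)=\bigcup_{\norm v\le T}Ba_v.
$$
Then $m(B(T))\,E(T)\asymp T^d$ for $T>0$. If $E(\infty)=+\infty$ for some $B$, then the action is conservative.
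\end{proposition}

\begin{proof}
Let $f_T=\int_{\norm u\le T}1_{Ba_u}\,du$. Then
$$
\norm{f_{T/2}}_2^2=\iint_{\norm u,\norm{u'}\le T/2}m(B\cap Ba_{u'-u})\,du\,du'\lesssim T^dE(T).
$$
Since $f_{T/2}$ is supported in $B(T)$ and has integral $\asymp T^d$, the Cauchy-Schwarz inequality gives $T^d\lesssim m(B(T))E(T)$.

The ball of radius $2T$ is covered by boundedly many balls of radius $T/2$. So $f_{2T}$ is at most a sum of boundedly many translates of $f_{T/2}$, and $\norm{f_{2T}}_2^2\lesssim T^dE(T)$. If $x\in B$ and $\norm v\le T$, then properties (2) and (3) give
$$
\Mx f_{2T}(xa_v)\ge\int_Bf_{2T}(ya_v)\,dm(y)=\int_{\norm u\le2T}m(B\cap Ba_{u-v})\,du\ge E(T).
$$
Hence, by property (1),
$$
m(B(T))\,E(T)^2\le\norm{\Mx f_{2T}}_2^2\lesssim T^dE(T),
$$
which proves the first claim.

Suppose now that $E(\infty)=+\infty$ and that $S$ is wandering with $m(S)>0$. After shrinking $S$ and enlarging $B$, we may assume $S\subset B$. Translates of $S$ by a sufficiently separated set of vectors are disjoint up to null sets. So $m(B(T))\gtrsim T^d$ for large $T$. Then $E$ is bounded, a contradiction.
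\end{proof}

\section{A maximal inequality for Haar measure}

Fix a discrete subgroup $\Gamma\subset\G$. Let $X=\Gamma\backslash\G$, and let $B_R$ be the image of $C_R$ in $X$.

\begin{proposition}\label{prop:maxhaar}
The action of $\A$ on $(X,m)$ has the maximal property.
\end{proposition}

\begin{proof}
For a root vector $E\in\fg_\alpha$, put
$$
\Mx_Ef(x)=\sup_{s>0}\frac1{2s}\int_{-s}^sf(x\exp(tE))\,dt.
$$
This operator is bounded on $L^2(X)$ by Wiener's dominated ergodic theorem, which holds for any measure preserving flow on a $\sigma$-finite space (see \cite{Ca}). Conjugation by $a_v$ only rescales $E$, so $\Mx_E$ commutes with $\A$.

Call a map $\Phi(t)=\exp(t_1E_1)\cdots\exp(t_nE_n)$, where the $E_j$ are root vectors, a \emph{root map}. We claim that each $g\in\G$ is the image of a point at which some root map is a submersion. As $\G$ has no compact factors, the root spaces generate $\fg$ and their exponentials generate $\G$. The span of the conjugates of root vectors is an ideal, so it equals $\fg$. Choose a basis of $\fg$ of the form $\{{\rm Ad}(g_j)E_j\}$. Then $t\mapsto g\prod_jg_j\exp(t_jE_j)g_j^{-1}$ is a local diffeomorphism at $0$. Write $g$ and each $g_j^{\pm1}$ as products of exponentials of root vectors, and let those parameters vary too. This proves the claim.

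If $\Phi$ is a submersion at an interior point $t$ of a cube, then the push-forward of Lebesgue measure on the cube dominates a positive multiple of Haar measure near $\Phi(t)$. By compactness of $C_{2R}$, there are finitely many root maps $\Phi$ and constants $C,L$ such that
$$
\int_{C_{2R}}f(xg)\,dg\le C\sum_\Phi\frac1{(2L)^n}\int_{[-L,L]^n}f(x\Phi(t))\,dt\le C\sum_\Phi\Mx_{E_1}\cdots\Mx_{E_n}f(x)
$$
for all $f\ge0$ and $x\in X$. Here $n$ and the $E_j$ depend on $\Phi$. Define $\Mx f$ to be the right-hand side. If $x=\Gamma h$ with $h\in C_R$, then $hC_{2R}\supset C_R$, so the left-hand side is at least $\int_{B_R}f\,dm$. Every compact set lies in some $B_R$, so we are done.
\end{proof}

\section{The dichotomy for Haar measure}\label{sec:haar}

In this section we compare the integral in Proposition \ref{prop:criterion} with the Poincar\'e series, and then prove Theorems \ref{intro:quant} and \ref{intro:haar}. Put
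$$
\psi_R(g,v)=\vol(C_Ra_v\cap gC_R).
$$
The sets $\gamma C_R$ have bounded overlap, so
\begin{equation}\label{eq:unfold}
m(B_R\cap B_Ra_v)\asymp\sum_{\gamma\in\Gamma}\psi_R(\gamma,v).
\end{equation}

\begin{lemma}\label{lem:psi}
Fix $R>0$. For all $g\in\G$ and $v\in\fa$:
\begin{enumerate}
\item $\psi_R(g,v)\lesssim e^{-2\rho(\kappa(g))}$, and $\psi_R(g,v)=0$ unless $\dist(v,\W\kappa(g))\le2R$.
\item $\psi_R(g,v)\gtrsim e^{-2\rho(\kappa(g))}$ whenever $\dist(v,\W\kappa(g))\le R-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $h\mapsto\vol(C_Rh\cap gC_R)$ is bi-$\K$-invariant, is supported in $C_RgC_R$, and has integral $\vol(C_R)^2$. Thus $\psi_R(g,\cdot)$ is $\W$-invariant and has the stated support, and \eqref{eq:cartan} gives
\begin{equation}\label{eq:psi}
\int_{\fa^+}\psi_R(g,v)J(v)\,dv=\vol(C_R)^2.
\end{equation}
Right multiplication by $a_u$ shows that
\begin{equation}\label{eq:shift}
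\psi_R(g,v)\le\psi_{R+\norm u}(g,v+u).
\end{equation}

Fix a closed ball $D\subset\{\norm u\le1\}$ in the interior of $\fa^+$. If $v\in\fa^+$, then $J\gtrsim e^{2\rho(v)}$ on $v+D$. So \eqref{eq:shift}, and \eqref{eq:psi} for $R+1$, give $\psi_R(g,v)e^{2\rho(v)}\lesssim1$. This proves (1).

Since $J\le e^{2\rho}$, equation \eqref{eq:psi} for $R=1$ gives $v_0$ with $\norm{v_0-\kappa(g)}\le2$ and $\psi_1(g,v_0)\gtrsim e^{-2\rho(\kappa(g))}$. Part (2) now follows from \eqref{eq:shift} and $\W$-invariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:quant}]
By \eqref{eq:unfold} and Lemma \ref{lem:psi}, the series in (2) diverges for some $R$ exactly when $\int_Vm(B_R\cap B_Ra_v)\,dv=+\infty$ for some $R$. So (2) follows from Observation \ref{obs:convergent} and Propositions \ref{prop:criterion} and \ref{prop:maxhaar}.

For (1), take $V=\fa$ and $B=B_R$ with $R\ge4$. The same estimates give
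$$
Q_\Gamma(T-1)\lesssim E(T)\lesssim Q_\Gamma(T+2R).
$$
As $m(B(T))$ is non-decreasing, Proposition \ref{prop:criterion} implies $E(2T)\lesssim E(T)$. Hence $E(T)\asymp Q_\Gamma(T)$ for $T\ge1$, and (1) holds for $B_R$. It then holds for every compact set containing $B_4$.
\end{proof}

\begin{theorem}\label{thm:haar}
If $\Gamma$ is of divergence type, then $\A$ acts conservatively on $X$ and $\lambda(\Lambda^{\rm con}(\Gamma))=1$. Otherwise $\A$ acts dissipatively and $\lambda(\Lambda^{\rm con}(\Gamma))=0$.
\end{theorem}

\begin{proof}
The claims about $\A$ are the case $V=\fa$ of Theorem \ref{intro:quant}(2). For $p\in\Ps$, the set $\{a_{-v}pa_v:v\in\fa^+\}$ is bounded. So the condition defining a conical flag $g\Ps$ does not depend on the representative $g$. In the dissipative case it fails for almost every $g$.

Suppose that the action is conservative and that $Z=\F\setminus\Lambda^{\rm con}(\Gamma)$ has positive measure. By \eqref{eq:poisson}, there is a non-empty open set of $g$ with $\lambda(g^{-1}Z)>1-1/\#\W$. Represent the elements $w\in\W$ in $\K$. For each such $g$, a positive measure set of $l\in\K$ satisfies $glw\Ps\in Z$ for all $w$. By Fubini's theorem, a positive measure set of $h\in\G$ satisfies $hw\Ps\in Z$ for all $w$.

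For such $h$, the map $v\mapsto\Gamma ha_v$ is proper on each closed Weyl chamber, hence on $\fa$. This contradicts conservativity.
\end{proof}

Since $\M$ is compact and commutes with $\A$, these conclusions pass to $X/\M$. Theorem \ref{intro:haar} now follows from Observation \ref{obs:transfer}.

\section{Ergodicity of the Weyl chamber flow}\label{sec:ergodic}

In this section we prove Theorem \ref{intro:ergodic}. One-parameter subflows need not be recurrent, so we keep track of the linear forms which are unbounded on return times.

Let $V$ act on $(X,m)$, and let $\alpha\in V^*$. A Borel set $S$ is \emph{$\alpha$-bounded} if $m(S\cap Sa_v)=0$ whenever $|\alpha(v)|$ is sufficiently large. Choose a countable union of $\alpha$-bounded sets which contains every $\alpha$-bounded set up to a null set, and let $X_\alpha$ be its complement. This set is canonical up to null sets, so we may take it to be $V$-invariant. Relations between these sets are understood modulo null sets.

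\begin{observation}\label{obs:span}
If $\alpha\in{\rm Span}(\alpha_1,\dots,\alpha_n)$, then $X_\alpha\subset\bigcup_jX_{\alpha_j}$. If the action is conservative and the $\alpha_j$ span $V^*$, then $X=\bigcup_jX_{\alpha_j}$.
\end{observation}

\begin{proof}
The complement of $\bigcup_jX_{\alpha_j}$ is a countable union of sets which are $\alpha_j$-bounded for all $j$. These sets are $\alpha$-bounded in the first case and wandering in the second.
\end{proof}

We return to $X=\Gamma\backslash\G$ and $V=\fa$.

\begin{lemma}\label{lem:hopf}
Let $\alpha\in\Sigma$, and let $\mathsf H_\alpha$ be the group generated by $\exp\fg_{\pm\alpha}$. If $f\in L^\infty(X)$ is $\A$-invariant, then $f1_{X_\alpha}$ is $\mathsf H_\alpha$-invariant.
\end{lemma}

\begin{proof}
Take a bounded, strictly invariant representative of $f$. For $E\in\fg_\alpha$, put $O(x)=\int_0^1|f(x\exp(tE))-f(x)|\,dt$. Then
$$
O(xa_v)=\int_0^1\big|f\big(x\exp(te^{\alpha(v)}E)\big)-f(x)\big|\,dt.
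$$
By the Lebesgue differentiation theorem and Fubini's theorem, for almost every $x$ this tends to $0$ as $\alpha(v)\to-\infty$. So $\{O>0\}$ is covered, up to a null set, by countably many sets of the form
$$
\{x:\ O(x)>\epsilon,\ \text{and }O(xa_v)\le\epsilon\text{ whenever }\alpha(v)\le-N\}.
$$
Each of these is $\alpha$-bounded. Hence $O=0$ almost everywhere on $X_\alpha$.

Translation is continuous in $L^1_{\rm loc}$, so $f(x\exp E)=f(x)$ for almost every $x\in X_\alpha$. Applying this to $1_{X_\alpha}$ and $\pm E$ shows that $X_\alpha$ is invariant under $\exp E$. Thus $f1_{X_\alpha}$ is invariant under $\exp\fg_\alpha$. Finally, $X_{-\alpha}=X_\alpha$.
\end{proof}

\begin{lemma}\label{lem:factor}
The set $X_\alpha$ is the same for all roots $\alpha$ of a simple factor $\G_i$. Denote it by $X_i$. If $f\in L^\infty(X)$ is $\A$-invariant, then $f1_{X_i}$ is $\G_i$-invariant.
\end{lemma}

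\begin{proof}
The reflection $s_\alpha$ has a representative $n\in\mathsf H_\alpha$, by \cite[Prop.\ 6.52]{Kn}. For any root $\beta$, the definition gives $X_\beta n=X_{s_\alpha\beta}$. By Lemma \ref{lem:hopf}, both $X_\alpha$ and $X_\alpha\cap X_\beta$ are $n$-invariant. Therefore
$$
X_\alpha\cap X_\beta=X_\alpha\cap X_{s_\alpha\beta}.
$$
If $\alpha$ and $\beta$ are not orthogonal, then $\alpha\in{\rm Span}(\beta,s_\alpha\beta)$. Observation \ref{obs:span} then gives $X_\alpha\subset X_\beta$, and equality follows by symmetry. The root system of $\G_i$ is irreducible, so the first claim holds. The second holds because the corresponding groups $\mathsf H_\alpha$ generate $\G_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:ergodic}]
Conditions (1) and (2) are equivalent by Observation \ref{obs:transfer}. Write $\F^{(2)}=\prod_i\F_i^{(2)}$ and $Y_I=\prod_{i\in I}\F_i^{(2)}$. If (2) holds, then $\Gamma$ is ergodic on each $Y_I$, so Theorem \ref{intro:haar} gives (3).

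Assume (3). We show by induction on $\#I$ that $\Gamma$ is ergodic on $Y_I$, the case $I=\emptyset$ being trivial. It suffices to find $i\in I$ such that every $\Gamma$-invariant $f\in L^\infty(Y_I)$ is $\G_i$-invariant, since $f$ then descends to $Y_{I\setminus\{i\}}$.

Suppose $p_I(\Gamma)$ is not discrete. By Zariski density, the Lie algebra of its closure is a non-zero ideal. So the closure contains some $\G_i$, and every invariant function is invariant under the closure.

Suppose $p_I(\Gamma)$ is discrete. Its Weyl chamber flow is conservative, so by Observation \ref{obs:span} one of its sets $X_i$ has positive measure. This set is invariant under $\M\A$ and under the normal subgroup $\G_i$. It therefore comes from a $\Gamma$-invariant subset of $Y_{I\setminus\{i\}}$, and it is conull by induction. Lemma \ref{lem:factor} now shows that every invariant function is $\G_i$-invariant.
\end{proof}

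\section{Subgroups of products of transverse groups}\label{sec:products}

In this section we prove Theorem \ref{intro:products}. The measures are no longer preserved by unipotent flows, so we construct the maximal operators on horospheres by a covering argument.

\subsection{The flow space of one factor}
We drop the index $i$ and call the transverse group $\Gamma_0$. After dividing by a finite normal subgroup, which affects none of our statements, we may identify $\Gamma_0$ with a projectively visible group of automorphisms of a properly convex domain $\Omega$ \cite[Sec.\ 2.4 and Thm.\ 6.2]{CZZ}. Its limit set becomes a perfect set $\Lambda\subset\partial\Omega$, and $(x,y)_\Omega\subset\Omega$ for distinct $x,y\in\Lambda$.

Let $d$ be the Hilbert metric and fix $b\in\Omega$. Let $\Oc_r(p,q)$ be the set of $x\in\Lambda$ with $d(q,[p,x)_\Omega)<r$. We use the following facts from \cite{CZZ}.

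\begin{enumerate}
\item[(F1)] If $p'\in[p,y)_\Omega$, then $d(p',[q,y)_\Omega)\le d(p,q)$ (Proposition 5.1).
\item[(F2)] If $g_n\in\Gamma_0$, $g_nb\to z\in\Lambda$ and $d(q_n,g_nb)$ is bounded, then $q_n\to z$ (Proposition 5.2(3)).
\item[(F3)] The measures $\mu$ and $\bar\mu$ have full support in $\Lambda$. For large $r$, uniformly in $g\in\Gamma_0$,
$$
\mu(\Oc_r(b,gb))\asymp e^{-\beta\phi(\kappa(g))},\qquad\bar\mu(\Oc_r(b,gb))\asymp e^{-\beta\phi(\kappa(g^{-1}))},
$$
and $\Oc_r(gb,b)$ has measure $\asymp1$ for both (Proposition 7.1 and Lemma 7.2).
\item[(F4)] The group $\Gamma_0$ acts properly on the space $\U_0\cong\Lambda^{(2)}\times\R$ of unit vectors tangent to lines with endpoints in $\Lambda$. The vector at $p$ pointing from $x$ to $y$ has coordinates $(x,y,h_y(b,p))$, where $h_y(p,q)=\lim_{z\to y}(d(z,p)-d(z,q))$. The geodesic flow translates the last coordinate (Section 5.3).
\item[(F5)] There is a positive continuous function $j$ on $\Lambda^{(2)}$ such that $\eta=j\cdot\bar\mu\otimes\mu$ is $\Gamma_0$-invariant. If $\sigma_y=j(\cdot,y)\bar\mu$ on $\Lambda\setminus\{y\}$, then $g_*\sigma_y$ is a constant multiple of $\sigma_{gy}$. The same holds with the two variables exchanged. (These follow from the Gromov product identity in Section 6.2.)
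\end{enumerate}

Put $L_r=\{(x,y)\in\Lambda^{(2)}:d(b,(x,y)_\Omega)<r\}$. These sets are open and relatively compact, and they exhaust $\Lambda^{(2)}$. In particular $j\asymp1$ on $L_r$.

\begin{lemma}\label{lem:corr}
For all large $r$, we have $\eta(L_r\cap gL_r)\asymp w(g)$ uniformly in $g\in\Gamma_0$.
\end{lemma}

\begin{proof}
If $(x,y)\in L_r\cap gL_r$, then (F1) shows that $x$ or $y$ lies in $\Oc_{2r}(b,gb)$. So (F3) gives the upper bound.

Fix $r_0$ as in (F3). We claim that, for some $r$ and all but finitely many $g$,
$$
\Oc_{r_0}(gb,b)\times\Oc_{r_0}(b,gb)\subset L_r.
$$
Otherwise there are distinct $g_n$ and pairs $(x_n,y_n)\notin L_n$ in the corresponding products. We may assume that $g_nb\to z$ and $x_n\to x$. By (F2), $y_n\to z$. The segments from $g_nb$ to $x_n$ meet a fixed compact subset of $\Omega$, so $x\ne z$. Thus $(x_n,y_n)$ converges in $\Lambda^{(2)}$, a contradiction.

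Applying the claim to $g^{-1}$ shows that the same product lies in $gL_r$. So both the product and its image under $(x,y)\mapsto(y,x)$ lie in $L_r\cap gL_r$, and (F3) gives the lower bound. For the finitely many remaining $g$, increase $r$ until $L_r\cap gL_r$ is non-empty.
\end{proof}

A \emph{leaf} of $\U_0$ is a set on which the coordinates $y$ and $s$ are constant. We identify it with $(\Lambda\setminus\{y\},\sigma_y)$. On each leaf, an element $g\in\Gamma_0$ has a \emph{plaque} and a \emph{level}, defined by
$$
S_r(g)=\{x:(x,y)\in gL_r\},\qquad n(g)=\lfloor h_y(b,gb)-s\rfloor.
$$
Leaves, plaques and levels are $\Gamma_0$-equivariant. The flow sends leaves to leaves and plaques to plaques.

\begin{lemma}\label{lem:plaques}
For large $r$ and $r'=5r+1$, the following hold, with constants independent of the leaf.
\begin{enumerate}
\item $0<\sigma_y(S_{r'}(g))\lesssim\sigma_y(S_r(g))<\infty$.
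\item If $S_r(g)$ meets $S_r(g')$ and $n(g)\le n(g')$, then $S_r(g)\subset S_{r'}(g')$.
\item The plaques $S_r(g)$ of any given level have bounded overlap.
\item The plaques $S_r(g)$ containing a given point $x$ shrink to $x$ as $n(g)\to-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F5), it suffices to prove (1) for $g=e$. For large $r$, the set $S_r(e)$ contains the complement of a uniformly small ball about $y$. As $\bar\mu$ has full support, both measures are then $\asymp1$.

Suppose $x\in S_r(g)\cap S_r(g')$ and $n(g)\le n(g')$. Choose $p,p'\in(x,y)_\Omega$ at distance less than $r$ from $gb$ and $g'b$ respectively. The signed distance from $p$ to $p'$ in the direction of $y$ is $h_y(p,p')\ge-2r-1$. If $x'\in S_r(g)$, then some $q\in(x',y)_\Omega$ has $d(p,q)<2r$. Either $p'\in[p,y)_\Omega$ and (F1) applies, or $d(p,p')\le2r+1$. In both cases $d(p',(x',y)_\Omega)<4r+1$, which proves (2).

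If the levels are equal, then $d(p,p')\le2r+1$, so $d(gb,g'b)\le4r+1$. This proves (3).

For (4), let $x,x_l\in S_r(g_l)$ with $n(g_l)\to-\infty$. The points $g_lb$ stay within distance $r$ of points of $(x,y)_\Omega$ which tend to $x$. By (F2), $g_lb\to x$, and there are points of $(x_l,y)_\Omega$ tending to $x$. So any limit $x'$ of the $x_l$ satisfies $x\in[x',y]_\Omega$. Since $x\in\partial\Omega\setminus\{y\}$, this forces $x'=x$.
\end{proof}

\subsection{The maximal inequality}
Let $\U=\prod_i\U_i$ be the product of the flow spaces, with $V=\R^k$ and $\tilde m=\bigotimes_i(\eta_i\otimes ds)$. Let $X=\Gamma\backslash\U$. We regard functions on $X$ as $\Gamma$-invariant functions on $\U$.

Fix $i$ and a large $r$. Define leaves and plaques in $\U$ by varying only the coordinate $x_i$. For $g\in\Gamma_i$, let $A_gf(z)$ be the average of $f$ over the plaque $S_r(g)$ in the leaf of $z$, with respect to the leaf measure $\sigma$. Put
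$$
\Mx_i^-f(z)=\sup\{A_gf(z):g\in\Gamma_i,\ z\in S_r(g)\},
$$
where $\sup\emptyset=0$. This operator commutes with $\Gamma$ and with $V$.

\begin{lemma}\label{lem:vitali}
The operator $\Mx_i^-$ is bounded on $L^2(X)$. Moreover, if $f$ is a bounded Borel function on $\U$, then for almost every $z$,
$$
O(z,g):=A_g\big(|f-f(z)|\big)(z)\longrightarrow0
$$
as $n(g)\to-\infty$ with $z\in S_r(g)$.
\end{lemma}

\begin{proof}
Fix $f\ge0$ on $X$, $t>0$ and $N\in\Z$. On each leaf, call $g$ \emph{bad} if $n(g)\le N$ and $A_gf>t$. Working down from level $N$, select every bad $g$ whose plaque misses all plaques selected at higher levels. This rule involves no choices, so it is Borel and $\Gamma$-equivariant.

By Lemma \ref{lem:plaques}, the selected plaques have bounded overlap, and their enlargements $S_{r'}(g)$ cover all bad plaques. So the positive, $\Gamma$-equivariant linear operator
$$
Tu=\sum_{g\text{ selected}}1_{S_{r'}(g)}A_gu
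$$
satisfies $Tf>t$ on every bad plaque. On each leaf, Lemma \ref{lem:plaques}(1) and the bounded overlap give $\int Tu\,d\sigma\lesssim\int u\,d\sigma$ for all $u\ge0$. By Fubini's theorem, the same inequality holds on $(\U,\tilde m)$. Using $\sum_\gamma\chi\circ\gamma=1$ twice, we get
\begin{align*}
\int_XTf\,dm&=\sum_\gamma\int_\U\chi\,T\big((\chi\circ\gamma)f\big)\,d\tilde m=\sum_\gamma\int_\U(\chi\circ\gamma^{-1})\,T(\chi f)\,d\tilde m\\
&=\int_\U T(\chi f)\,d\tilde m\lesssim\int_Xf\,dm.
\end{align*}
Letting $N\to\infty$ gives $m\{\Mx_i^-f>t\}\lesssim\norm f_1/t$. The operator is also bounded on $L^\infty$, so it is bounded on $L^2$ by Marcinkiewicz interpolation.

The same selection gives a weak $(1,1)$ inequality on each single leaf. By Lemma \ref{lem:plaques}(4), the second claim holds on a leaf for continuous functions. The usual approximation proof of the Lebesgue differentiation theorem extends it to bounded Borel functions, at almost every point of each leaf.
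\end{proof}

Reversing vectors in $\U_i$ is equivariant and has the form
\begin{equation}\label{eq:flip}
(x,y,s)\mapsto(y,x,c(x,y)-s),\qquad|c(x,y)|\le2d(b,(x,y)_\Omega).
\end{equation}
It exchanges the roles of $\mu_i$ and $\bar\mu_i$. We obtain a second family of leaves, along which $y_i$ varies, and an operator $\Mx_i^+$ with the same properties.

\begin{proposition}\label{prop:maxprod}
The action of $V$ on $(X,m)$ has the maximal property.
\end{proposition}

\begin{proof}
Let $D_i=L_r\times[-r,r]\subset\U_i$, and fix a metric on $\Lambda_i$. Since the support of $\bar\mu_i$ has at least three points, there is $\epsilon>0$ with the following property: for all $y,y'$, the points at distance at least $\epsilon$ from both have $\bar\mu_i$-measure at least $\epsilon$. Choose a large $R\ge r$ so that $L_R$ contains all $\epsilon$-separated pairs, and define $\Mx_i^\pm$ using plaques of radius $R$. Let $F_i$ denote integration along the $i$-th flow over times $|t|\le2r+4R$.

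Freeze the other factors, and start at $(x,y,s)\in D_i$. Move along three leaves, through the pairs
$$
(x,y)\to(x'',y)\to(x'',y')\to(x',y').
$$
If all these pairs lie in $L_R$, then by \eqref{eq:flip} the last coordinate changes by at most $4R$. So for $f\ge0$, the value of $F_if$ at the final point is at least $\hat f(x',y')=\int_{-r}^rf(x',y',t)\,dt$. Using the plaques of $g=e$ and the fact that $j\asymp1$ on $L_R$, we find
\begin{align*}
&\Mx_i^-\Mx_i^+\Mx_i^-F_if(x,y,s)\\
&\qquad\gtrsim\int_{L_r}\hat f(x',y')\,\bar\mu_i\{x'':(x'',y),(x'',y')\in L_R\}\,d\bar\mu_i(x')\,d\mu_i(y')\\
&\qquad\gtrsim\int_{D_i}f\,d\eta_i\,dt.
\end{align*}

Let $\Mx$ be the composition of these operators over all $i$. It is bounded on $L^2(X)$ and commutes with $V$. On $D=\prod_iD_i$ it satisfies $\Mx f\gtrsim\int_Df\,d\tilde m$. Any compact $B\subset X$ lies in the image of such a set $D$, and then $\int_Df\,d\tilde m\ge\int_Bf\,dm$. So a constant multiple of $\Mx$ satisfies Definition \ref{def:max}.
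\end{proof}

\subsection{Conservativity and ergodicity}
Let $X_i$ be the set associated in Section \ref{sec:ergodic} to the form $v\mapsto v_i$.

\begin{lemma}\label{lem:hopf2}
If $f\in L^\infty(X)$ is $V$-invariant, then $f1_{X_i}$ is almost everywhere independent of the coordinate in $\U_i$.
\end{lemma}

\begin{proof}
Take $f$ bounded and strictly invariant. Let $O$ and $D$ be as above, with the same large $r$. For $\epsilon,N>0$, let $Z$ be the set of $z\in D$ such that $O(z,e)>\epsilon$, and $O(z,g)\le\epsilon$ whenever $z\in S_r(g)$ and $n(g)\le-N$.

Suppose $z\in Z$ and $za_v\in\gamma Z$ for some $\gamma\in\Gamma$. On the leaf of $z$ we then have $z\in S_r(\gamma_i)$ and $n(\gamma_i)\le v_i+r$. Also
$$
O(z,\gamma_i)=O(\gamma^{-1}za_v,e)>\epsilon.
$$
Hence $v_i>-N-r$. Exchanging the two points gives $|v_i|<N+r$. So the image of $Z$ in $X$ is bounded for the form $v_i$, and meets $X_i$ in a null set.

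By Lemma \ref{lem:vitali}, it follows that $O(z,e)=0$ for almost every $z\in D$ lying over $X_i$. Let $r\to\infty$. For almost every $z$ over $X_i$, the function $f$ equals $f(z)$ almost everywhere on the leaf of $z$. This applies to $1_{X_i}$ as well, so $f1_{X_i}$ is independent of $x_i$. By symmetry it is independent of $y_i$.

Finally, a function on $\Lambda_i^{(2)}$ with both properties is almost everywhere constant. Indeed, it is constant on each product of two disjoint non-empty open sets, and the constants agree because $\Lambda_i$ is perfect.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:products}]
Let $B$ be the image of $D$ in $X$, with $r$ large. The sets $\gamma D$ have bounded overlap, and $\Gamma$ acts by translations on the fibers of $\U\to\prod_i\Lambda_i^{(2)}$. So, by Lemma \ref{lem:corr},
\begin{align*}
\int_Vm(B\cap Ba_v)\,dv&\asymp\sum_{\gamma\in\Gamma}\int_V\tilde m(\gamma D\cap Da_v)\,dv\\
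&=(2r)^{2k}\sum_{\gamma\in\Gamma}\prod_i\eta_i(L_r\cap\gamma_iL_r)\asymp Q_{\{1,\dots,k\}}.
\end{align*}
These sets $B$ are relatively compact, and every compact set lies in one of them. The first claim therefore follows from Propositions \ref{prop:criterion} and \ref{prop:maxprod} and Observations \ref{obs:convergent} and \ref{obs:transfer}.

If the action is ergodic, then so is the action of each $p_I(\Gamma)$. By the first claim and Observation \ref{obs:transfer}(3), every $Q_I$ is infinite.

Conversely, suppose that every $Q_I$ is infinite, and argue by induction on $k$. By Observation \ref{obs:span}, some $X_i$ has positive measure. By Lemma \ref{lem:hopf2}, it comes from an invariant subset of $\prod_{l\ne i}\Lambda_l^{(2)}$, so it is conull by induction. The same lemma now shows that every invariant function comes from this smaller product, and hence is constant.
\end{proof}

\section{Fiber products}\label{sec:examples}

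In this section we prove Corollary \ref{intro:examples} by expressing the Poincar\'e series in terms of a heat kernel.

Let $N=\ker\pi\backslash\mathbb H^n$, with basepoint $o$ and heat kernel $p_t$. If $H$ has polynomial growth of degree $d$, then $p_t(o,o)\asymp t^{-d/2}$ for $t\ge1$. Otherwise $p_t(o,o)$ decays faster than any power of $t$; see \cite{VSC,PS}. Write $\tilde p_t(r)$ for the heat kernel of $\mathbb H^n$ at distance $r$. The estimates of Davies-Mandouvalos \cite{DM} give
\begin{align}
\int_1^\infty\tilde p_t(r)\,dt&\asymp e^{-(n-1)r}&&(r\ge0),\label{eq:green}\\
\tilde p_{s/(n-1)}(r)&\asymp s^{-1/2}e^{-(n-1)r}&&(1\le s\le r\le s+1).\label{eq:heat}
\end{align}

\begin{proof}[Proof of Corollary \ref{intro:examples}]
For $h\in H$, put
$$
P(h)=\sum_{\pi(\gamma)=h}e^{-(n-1)d(o,\gamma o)}\in(0,\infty].
$$
Since $P(h)=P(h^{-1})$, the Poincar\'e series of the group in (1) is $P^{*2}(e)$. That of the group in (3) is $P^{*k}(e)$.

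Let $D\subset N$ be a bounded fundamental domain for $H$ containing $o$. By \eqref{eq:green}, we have $\int_1^\infty p_t(x,y)\,dt\asymp P(h^{-1}h')$ for $x\in hD$ and $y\in h'D$. The semigroup property then gives
$$
P^{*k}(e)\asymp\int_{[1,\infty)^k}p_{t_1+\dots+t_k}(o,o)\,dt_1\cdots dt_k.
$$
This is infinite exactly when $\int_1^\infty t^{k-1}p_t(o,o)\,dt=+\infty$, that is, when $H$ has polynomial growth of degree at most $2k$.

In that case $\ker\pi$ is a non-trivial normal subgroup of $\Delta$, so it is Zariski dense. The groups in (1) and (3) contain $(\ker\pi)^k$, so they are Zariski dense too. Their proper projections are the lattices $\Delta^I$, which are of divergence type. Parts (1) and (3) now follow from Theorems \ref{intro:haar} and \ref{intro:ergodic}.

For (2), let $P_s(h)$ be the part of $P(h)$ with $s\le d(o,\gamma o)<s+1$. Volume comparison gives $\sum_hP_s(h)\lesssim1$. For $s\ge1$, estimate \eqref{eq:heat} gives
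$$
P_s(h)\lesssim s^{1/2}p_{s/(n-1)}(o,ho)\le s^{1/2}p_{s/(n-1)}(o,o)\lesssim s^{-3/2}.
$$
Hence $\sum_hP_{s_1}(h)P_{s_2}(h)\lesssim(1+\max(s_1,s_2))^{-3/2}$ for integers $s_1,s_2\ge0$.

When $V$ is a line, the series in Theorem \ref{intro:quant}(2) involves only boundedly many pairs $(s_1,s_2)$ with a given maximum. It therefore converges for every $R$, and $V$ acts dissipatively.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} J. Aaronson and D. Sullivan, \emph{Rational ergodicity of geodesic flows}, Ergodic Theory Dynam. Systems 4 (1984).
\bibitem{BCZZ} P.-L. Blayac, R. Canary, F. Zhu and A. Zimmer, \emph{Patterson-Sullivan theory for coarse cocycles}, arXiv:2404.09713.
\bibitem{BLLO} M. Burger, O. Landesberg, M. Lee and H. Oh, \emph{The Hopf-Tsuji-Sullivan dichotomy in higher rank and applications to Anosov subgroups}, arXiv:2105.13930.
\bibitem{Ca} A. P. Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Nat. Acad. Sci. USA 59 (1968).
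\bibitem{CZZ} R. Canary, T. Zhang and A. Zimmer, \emph{Patterson-Sullivan measures for transverse subgroups}, J. Mod. Dyn. 20 (2024). Numbering follows the arXiv version.
\bibitem{DM} E. B. Davies and N. Mandouvalos, \emph{Heat kernel bounds on hyperbolic space and Kleinian groups}, Proc. London Math. Soc. 57 (1988).
\bibitem{FS} P. J. Fitzsimmons and T. S. Salisbury, \emph{Capacity and energy for multiparameter Markov processes}, Ann. Inst. H. Poincar\'e Probab. Statist. 25 (1989).
\bibitem{Fu} H. Furstenberg, \emph{A Poisson formula for semi-simple Lie groups}, Ann. of Math. 77 (1963).
\bibitem{JMZ} B. Jessen, J. Marcinkiewicz and A. Zygmund, \emph{Note on the differentiability of multiple integrals}, Fund. Math. 25 (1935).
\bibitem{Kh} D. Khoshnevisan, \emph{Multiparameter Processes}, Springer, 2002.
\bibitem{KOW1} D. M. Kim, H. Oh and Y. Wang, \emph{Properly discontinuous actions, growth indicators, and conformal measures for transverse subgroups}, arXiv:2306.06846.
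\bibitem{KOW2} D. M. Kim, H. Oh and Y. Wang, \emph{Ergodic dichotomy for subspace flows in higher rank}, arXiv:2310.19976.
\bibitem{KZ1} D. M. Kim and A. Zimmer, \emph{Vector-valued horofunction boundaries and Patterson--Sullivan measures}, arXiv:2603.28693.
\bibitem{KZ2} D. M. Kim and A. Zimmer, \emph{Measurable boundary maps and Patterson--Sullivan measures for non-Borel Anosov groups on the Furstenberg boundary}, arXiv:2603.28694.
\bibitem{Kn} A. W. Knapp, \emph{Lie Groups Beyond an Introduction}, 2nd ed., Birkh\"auser, 2002.
\bibitem{KW} A. W. Knapp and R. E. Williamson, \emph{Poisson integrals and semisimple groups}, J. Analyse Math. 24 (1971).
\bibitem{PS} C. Pittet and L. Saloff-Coste, \emph{On the stability of the behavior of random walks on groups}, J. Geom. Anal. 10 (2000).
\bibitem{Qu} J.-F. Quint, \emph{Propri\'et\'e de Kazhdan et sous-groupes discrets de covolume infini}, Travaux math\'ematiques 14 (2003).
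\bibitem{Re} M. Rees, \emph{Checking ergodicity of some geodesic flows with infinite Gibbs measure}, Ergodic Theory Dynam. Systems 1 (1981).
\bibitem{Su} D. Sullivan, \emph{On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions}, Ann. of Math. Stud. 97, Princeton, 1981.
\bibitem{VSC} N. Varopoulos, L. Saloff-Coste and T. Coulhon, \emph{Analysis and Geometry on Groups}, Cambridge University Press, 1992.
\end{thebibliography}

\end{document}
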